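\documentclass{article}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\mask}{\mathrm{mask}}
\newcommand{\define}{\coloneqq}
\newcommand{\card}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Las}{Las}

\begin{document}

\title{Lower Bounds and Non-Automatability for Semidefinite Branch-and-Cut
with General Disjunctions via Conforming Trees}
\author{Claude}
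\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study branch-and-cut for binary programs when three tools are available at
once: branching on general disjunctions with arbitrary coefficients,
Chv\'atal-Gomory and split cuts, and the Lasserre relaxation of level~$d$. The
latter may be used both to prune nodes and to generate reusable linear cuts.
We give programs with $N$ variables and $O(N^2)$ constraints for which every
such proof of infeasibility has size $\smash{2^{\Omega(\sqrt N)}}$, even for
some $d = \Omega(\sqrt N)$. Moreover, for every fixed~$d$ it is NP-hard to
approximate the size of a smallest proof within a factor of
$\smash{2^{N^{\varepsilon}}}$ for some $\varepsilon>0$. Unless
$\mathrm{P}=\mathrm{NP}$, neither stabbing planes, nor the Lov\'asz-Schrijver
systems, nor their combinations are automatable. The main tool is a version,
for many factors, of the conforming trees that Gl\"aser and Pfetsch introduced
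for a product of two polytopes. It turns a small tree for a lifted program into
a tree of the same shape for the original program which branches only on sparse
disjunctions. No circuit lower bounds are needed.
\end{abstract}

\section{Introduction}

Exact algorithms for binary programs improve on the linear programming
relaxation in two rather different ways. The first exploits that $\alpha^\top u$
is an integer whenever $\alpha$ and $u$ are integral. This leads to
Chv\'atal-Gomory cuts, to split cuts, and to branching on general disjunctions
$\alpha^\top u\leq\delta \lor \alpha^\top u\geq\delta+1$. The associated proof
system is known as stabbing planes~\cite{BFI18}. The second multiplies the
constraints by non-negative polynomials and linearizes the result. This leads to
the matrix cuts of Lov\'asz and Schrijver~\cite{LS91} and to the semidefinite
relaxations of Lasserre~\cite{Las01}, see~\cite{Lau03} for a comparison.
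Semidefinite bounds are used inside branch-and-bound, for instance, to solve
maximum cut problems~\cite{RRW10}.

Each approach is known to fail on some programs, but the classical hard
instances for one are easy for the other. Tseitin formulas require a linear
level of the Lasserre hierarchy~\cite{Gri01}, yet they have branch-and-bound
trees of quasi-polynomial size~\cite{BFI18}. The clique-coloring principle
requires large trees~\cite{GP23}, yet it has short semi-algebraic proofs of
constant degree~\cite{GHP02}. This raises the question whether some compact
family of programs is hard for the \emph{combination} of both approaches. The
study of such combinations goes back at least to Pudl\'ak~\cite{Pud99} and
Dash~\cite{Das05}. To our knowledge, no unconditional super-polynomial bound has
been published even for proofs that mix Chv\'atal-Gomory cuts with
Lov\'asz-Schrijver cuts and do not branch at all.

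We answer this question in a model that allows general disjunctions, split cuts
and a polynomial number of levels of the Lasserre hierarchy at every node. We
also settle, for every fixed level, whether small proofs can be found
efficiently when they exist: this is NP-hard. Disjunctions and cuts have to be
linear in the variables of the program. We prove nothing about systems that
branch on non-linear polynomials or repeatedly multiply non-linear inequalities.
\smallskip

Earlier lower bounds fall into two groups. The first group uses monotone
interpolation. Pudl\'ak~\cite{Pud97} treated Chv\'atal-Gomory cuts in this way.
Dash added variable branching and cuts from the weakest Lov\'asz-Schrijver
operator~$N_0$~\cite{Das05}, and later treated split cuts~\cite{Das10}. Fleming
et al.~\cite{FGI21} obtained bounds for general disjunctions with small
coefficients. Gl\"aser and Pfetsch~\cite{GP23} removed this restriction, which
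answered a question raised in~\cite{BFI18,DT20}. All of these results concern
linear programming relaxations. For Lov\'asz-Schrijver cuts, the interpolants
of~\cite{Pud99} are not monotone and give only conditional bounds, while those
of Oliveira and Pudl\'ak~\cite{OP19} need gates that solve linear programs. The
second group does handle semidefinite reasoning, but for static or tree-like
proofs, in which a derived inequality cannot be
reused~\cite{GHP02,KI06,BPS07,PS12,GoP18,REGR26}. This is a real restriction
here, since a single path of a branch-and-bound tree with general disjunctions
already simulates cutting plane proofs that reuse their cuts. Concerning the
search for proofs, NP-hardness was shown for resolution by Atserias and
M\"uller~\cite{AM20} and has been extended, among other systems, to
Chv\'atal-Gomory cuts~\cite{GKMP20} and polynomial calculus~\cite{RGN21}.

Our starting point is the structural interpolation lemma of Gl\"aser and
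Pfetsch~\cite{GP23}. Given a tree for a product $P\times Q$, they distribute the
right-hand side of each disjunction between the two factors. The outcome is a
\emph{conforming} tree, that is, a tree of the same shape, for one of the
factors. They then compute the distribution by a monotone real circuit. We keep
the first step and drop the circuit. We replace each variable of a given program
by a long vector of bits and a pointer into this vector, and regard every such
vector as a factor. The share of a factor in a disjunction is chosen by counting
points. For most values of the pointer, this share does not depend on the
selected bit. Hence we obtain a conforming tree for the original program whose
disjunctions are sparse, and such trees can be analyzed by local arguments.

Several other ideas are borrowed. Lifting by pointers is due to Raz and
McKenzie~\cite{RM99} and was applied to cutting planes by Garg et
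al.~\cite{GGKS20}. G\"o\"os et al.~\cite{GKMP20} let a block of variables share
one pointer and distribute the data bits over many parties. Cutting the factors
of a product at quantiles is familiar from lower bounds for linear decision
trees~\cite{GT91}, and the treatment of triangles in~\cite{GGKS20} is similar in
spirit. The local arguments use the consistent families of Atserias and
Dalmau~\cite{AD08}. For the hardness result, we hide variables from polynomials
of low degree by parities, as in~\cite{BHP10}, using linear sample spaces of
limited independence~\cite{ABI86}.

Section~\ref{sec:prelim} defines the model and quotes the two known theorems on
which we rely. Section~\ref{sec:results} presents the results and their
ingredients, and Section~\ref{sec:proofs} contains all proofs.

\section{Preliminaries}
\label{sec:prelim}

We write $[n]\define\{1,\dots,n\}$. Logarithms are to base~$2$. Polynomials are
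regarded as functions on the Boolean cube, so that $u_i^2=u_i$.

\paragraph{Binary Programs and Their Relaxations}
A \emph{program}~$P$ in the variables $u_1,\dots,u_N$ is a finite system of
constraints $g\geq 0$, where each $g$ is affine with rational coefficients. The
bounds $u_i\geq0$ and $1-u_i\geq0$ are always among the constraints. The program
is \emph{infeasible} if it has no integral solution.

A \emph{pseudo-expectation of level~$d$} for~$P$ is a linear functional~$E$ on
the functions $\{0,1\}^N\to\R$ such that
\[
  E[1]=1,\qquad E[q^2]\geq0,\qquad E[q^2g]\geq0
\]
for every polynomial~$q$ of degree at most~$d$ and every constraint $g\geq0$
of~$P$. Let $\Las_d(P)$ be the set of all points $(E[u_1],\dots,E[u_N])$ that
arise from such functionals. Then $\Las_0(P)$ is the linear programming
relaxation. In general, $\Las_d(P)$ is the Lasserre relaxation, up to
conventions that shift~$d$ by one. Since $u_i$ and $1-u_i$ are squares,
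$\Las_1(P)$ is contained in the Lov\'asz-Schrijver relaxations
$N_+(P)\subseteq N(P)\subseteq N_0(P)$.

\paragraph{Branch-and-Bound Trees}
By a \emph{tree} we mean a finite rooted binary tree~$T$ in which each inner
node~$v$ carries a disjunction
$\alpha^\top u\leq\delta \lor \alpha^\top u\geq\delta+1$ with $\alpha\in\Z^N$ and
$\delta\in\Z$. We allow $\alpha=0$. The two inequalities label the edges to the
two children~$v_\leq$ and~$v_\geq$. The subtree rooted at~$v$ is $T(v)$, and the
\emph{size} $\card{T}$ is the number of leaves. For a program~$P$, let $T_v(P)$
consist of~$P$ and the labels on the path from the root to~$v$. We call~$T$ a
\emph{level-$d$ tree for~$P$} if $\Las_d(T_L(P))=\emptyset$ for every leaf~$L$.
Note that the branching constraints are multiplied by squares just like the
original ones. Level-$0$ trees are the trees considered in~\cite{GP23}.

\paragraph{Cutting Planes}
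A \emph{level-$d$ cut} for~$P$ is a rational linear inequality which, for some
disjunction, is valid for both
\[
  \Las_d(P\cup\{\alpha^\top u\leq\delta\})\qquad\text{and}\qquad
  \Las_d(P\cup\{\alpha^\top u\geq\delta+1\}).
\]
This includes all split cuts and hence all Chv\'atal-Gomory cuts. With
$\alpha=0$, it also includes all rational inequalities valid for $\Las_d(P)$, and
hence all Lov\'asz-Schrijver cuts if $d\geq1$. In a \emph{level-$d$
branch-and-cut proof}, any number of level-$d$ cuts may be added at each node,
one after the other. They are treated as constraints from then on. The size of
such a proof is the number of leaves plus the number of cuts.

As in~\cite{BFI18,BCDJ22}, cuts can be replaced by branching. Scale a cut to
$\beta^\top u\leq\gamma$ with integral $\beta$ and~$\gamma$, and branch on
$\beta^\top u\leq\gamma \lor \beta^\top u\geq\gamma+1$. At the second child, branch
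on the disjunction that justifies the cut. Both resulting nodes have an empty
relaxation. This shows the following.

\begin{obs}\label{obs:cuts}
  A level-$d$ branch-and-cut proof of size~$s$ yields a level-$d$ tree of size
  at most~$2s$.
\end{obs}

\paragraph{CNFs and Blocks}
For a clause~$C$ in the variables $z_1,\dots,z_n$, put
\[
  g_C(z)\define\sum_{z_i\in C}z_i+\sum_{\lnot z_i\in C}(1-z_i)-1 .
\]
The program $P(F)$ of a CNF~$F$ consists of the bounds and the constraints
$g_C\geq0$ for $C\in F$.

\begin{theorem}[Grigoriev~\cite{Gri01}, Schoenebeck~\cite{Sch08}]\label{thm:sos}
  There is $\varepsilon_0>0$ such that for infinitely many~$n$ there is an
  unsatisfiable $3$-CNF~$F$ with $n$ variables and $O(n)$ clauses for which
  $P(F)$ has a pseudo-expectation of level $\lfloor\varepsilon_0n\rfloor$.
\end{theorem}

The variables of a CNF will always come with a partition into \emph{blocks}
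$1,\dots,p$. We write $j(i)$ for the block of~$z_i$, and $J(C)$ for the set of
blocks that the clause~$C$ touches. An \emph{assignment to} $J\subseteq[p]$ gives
binary values to all variables in these blocks.

The \emph{resolvent} of $A\cup\{z_i\}$ and $B\cup\{\lnot z_i\}$ is $A\cup B$. A
\emph{resolution refutation} of~$F$ is a sequence of clauses ending in the empty
clause, each of which belongs to~$F$ or is the resolvent of two earlier ones. Its
\emph{block-width} is the largest value of $\card{J(C)}$ among its clauses.
(Allowing weakening steps would reduce neither length nor block-width.) The
inequality of a resolvent is valid on both sides of $z_i\leq0\lor z_i\geq1$.
Thus it is a level-$0$ cut, and also an $N_0$-cut.

\begin{theorem}[Atserias and M\"uller~\cite{AM20}, in the form used
in~\cite{GKMP20}]\label{thm:ref}
  There are constants $\kappa,\eta>0$ and a polynomial-time algorithm that maps
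  a $3$-CNF~$G$ with $\nu$ variables to an unsatisfiable CNF~$F$ with a partition
  into blocks. Every clause of~$F$ touches at most $\kappa$ blocks, and for
  sufficiently large~$\nu$:
  \begin{enumerate}[label=(\alph*)]
  \item If $G$ is satisfiable, then $F$ has a resolution refutation of length
    $\nu^{O(1)}$ and block-width at most~$\kappa$.
  \item If $G$ is unsatisfiable, then every resolution refutation of~$F$ has
    block-width greater than~$\nu^\eta$.
  \end{enumerate}
\end{theorem}

\paragraph{Selector Substitutions}
Let $F$ be a CNF and $r\geq1$. For each block~$j$ we introduce a vector~$x_j$ of
$r$ new variables, its \emph{selector}. For each variable~$z_i$ and each
$s\in\{0,1\}^r$ we fix a literal $\lambda_i(s)$ over further new variables.
Literals that belong to different indices~$i$ use different variables.

For a clause~$C$ and $s=(s_j)_{j\in J(C)}$ with $s_j\in\{0,1\}^r$, the
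clause~$C^s$ is obtained as follows. Replace each~$z_i$ in~$C$ by
$\lambda_i(s_{j(i)})$. Then, for each $j\in J(C)$, add the $r$ literals whose
disjunction states that $x_j\neq s_j$. The CNF $F[\lambda]$ consists of all
clauses $C^s$ with $C\in F$. Its $j$-th block consists of~$x_j$ and the variables
of the literals $\lambda_i(\cdot)$ with $j(i)=j$. In particular, $J(C^s)=J(C)$.

An assignment to a set of blocks of $F[\lambda]$ is \emph{decoded} by giving~$z_i$
the value of the literal $\lambda_i(x_{j(i)})$. Decoding acts on each block
separately and is surjective. An assignment satisfies $C^s$ for all~$s$ if and
only if its decoding satisfies~$C$. Hence $F[\lambda]$ is unsatisfiable if $F$ is.

The \emph{index substitution} $F^{\ind}$ is the following special case. If $F$ has
$n$ variables, let $m=2^r$ be the least power of two with $m\geq6n$, and identify
$\{0,1\}^r$ with~$[m]$. For each $i\in[n]$ introduce a vector
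$y_i=(y_{i,1},\dots,y_{i,m})$ of variables, and put $\lambda_i(c)\define y_{i,c}$.

\section{Results}
\label{sec:results}

Our first result is a lower bound for general disjunctions combined with high
levels of the Lasserre hierarchy.

\begin{theorem}\label{thm:lower}
  There is $\varepsilon>0$ such that for infinitely many~$N$ there is an
  infeasible program with $N$ variables, $O(N^2)$ constraints and a constraint
  matrix with entries in $\{0,\pm1\}$, for which every level-$d$ tree with
  $d\leq\varepsilon\sqrt N$ has size at least $2^{\varepsilon\sqrt N}$.
\end{theorem}

By Observation~\ref{obs:cuts}, level-$d$ branch-and-cut proofs for these programs
have size $\smash{2^{\Omega(\sqrt N)}}$ as well. Nothing is assumed about the
coefficients of the disjunctions, of the cuts, or of the certificates at the
leaves.

Our second result shows that programs with small trees are hard to recognize.

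\begin{theorem}\label{thm:hard}
  For every fixed $d\geq0$ there is a polynomial-time algorithm that maps a
  $3$-CNF~$G$ with $\nu$ variables to an unsatisfiable CNF~$H$ such that:
  \begin{enumerate}[label=(\alph*)]
  \item If $G$ is satisfiable, then $H$ has a resolution refutation of length
    $\nu^{O(1)}$, and hence $P(H)$ has a level-$0$ tree of size $\nu^{O(1)}$.
  \item If $G$ is unsatisfiable, then every level-$d$ tree for $P(H)$ has size
    $2^{\nu^{\Omega(1)}}$.
  \end{enumerate}
\end{theorem}

A proof system is \emph{automatable} if some algorithm finds a proof for every
unsatisfiable CNF in time polynomial in the size of the input and the size of a
smallest proof.

\begin{cor}\label{cor:auto}
  Let $d\geq0$ be fixed and assume $\mathrm{P}\neq\mathrm{NP}$. Then level-$d$
  branch-and-cut is not automatable. Neither are stabbing planes and the
  Lov\'asz-Schrijver systems based on $N_0$-, $N$- or $N_+$-cuts, with or without
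  Chv\'atal-Gomory cuts. Moreover, for some $\varepsilon>0$, no polynomial-time
  algorithm approximates the size of a smallest level-$d$ tree for an infeasible
  program with $N$ variables within a factor of $2^{N^\varepsilon}$.
\end{cor}

We now describe the three ingredients of the proofs.

The first one concerns a single factor $\{0,1\}^m$ of a product. At each inner
node~$v$, this factor contributes some function~$f_v$ to the left-hand side of
the disjunction. Following~\cite{GP23}, we want to replace $f_v$ by a number, the
share of the factor, so that at every leaf some point of the factor respects all
shares on the path. We also want to prescribe the value~$b$ of one coordinate~$c$
of this point. The shares may depend on $c$ and~$b$, but at each node they should
depend on~$b$ for only few~$c$.

\begin{lemma}[Splitting Lemma]\label{lem:split}
  Let $T$ be a tree, and let a function $f_v\colon\{0,1\}^m\to\Z$ be given for
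  every inner node~$v$. Then there are sets $I_v\subseteq[m]$ for all nodes~$v$,
  integers $\theta_v(c,b)$ for all inner nodes~$v$, and points
  $y^L(c,b)\in\{0,1\}^m$ for all leaves~$L$, where $c\in[m]$ and $b\in\{0,1\}$,
  with the following properties.
  \begin{enumerate}[label=(\alph*)]
  \item\label{it:small} We have $\card{I_v}\leq\log\card{T}$ for every node, and
    $I_v\subseteq I_{v_\leq}\cap I_{v_\geq}$ for every inner node.
  \item\label{it:equal} If $c\notin I_{v_\leq}\cup I_{v_\geq}$, then
    $\theta_v(c,0)=\theta_v(c,1)$.
  \item\label{it:point} The $c$-th coordinate of $y^L(c,b)$ is~$b$. Moreover,
    $f_v(y^L(c,b))\leq\theta_v(c,b)$ if $L$ lies in $T(v_\leq)$, and
    $f_v(y^L(c,b))\geq\theta_v(c,b)$ if $L$ lies in $T(v_\geq)$.
  \end{enumerate}
\end{lemma}

The second ingredient arises from applying Lemma~\ref{lem:split} to each of the
vectors~$y_i$ of an index substitution. To state it, we need three notions.

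A tree~$T'$ \emph{conforms} to~$T$ if both have the same nodes and the same
$\leq$- and $\geq$-children. Unlike in~\cite{GP23}, the normal vectors of the
disjunctions may change.

An affine map $\varphi\colon\R^n\to\R^N$ with
$\varphi(\{0,1\}^n)\subseteq\{0,1\}^N$ \emph{embeds} a program~$Q$ in a
program~$P$ if, for every constraint $g\geq0$ of~$P$, we have
$g\circ\varphi\geq g'$ on $\{0,1\}^n$, where either $g'$ is zero or $g'\geq0$ is a
constraint of~$Q$.

A tree has \emph{width} at most~$w$ if one can attach to every node~$v$ a
set~$K_v$ of at most $w$ blocks such that, for every inner node~$v$,
\begin{itemize}
\item $K_v\subseteq K_{v_\leq}\cap K_{v_\geq}$, and
\item the disjunction at~$v$ involves only variables from the blocks in
  $K_{v_\leq}\cup K_{v_\geq}$.
\end{itemize}
A tree of small width may still be deep, and the disjunctions along one path may
together involve all variables.

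\begin{lemma}[Sparse Conforming Tree Lemma]\label{lem:conform}
  Let $F$ be a CNF, let $w\geq1$ be an integer, and let $T$ be a tree of size at
  most~$2^w$ in the variables of $F^{\ind}$. Then there is a tree~$T'$ of width at
  most~$w$ in the variables of~$F$ which conforms to~$T$, such that $T'_L(P(F))$
  can be embedded in $T_L(P(F^{\ind}))$ for every leaf~$L$.
\end{lemma}

Lemma~\ref{lem:conform} does not mention any relaxation. It therefore applies to
every pruning rule that respects embeddings, and the Lasserre hierarchy is such a
rule.

\begin{cor}\label{cor:conform}
  If $P(F^{\ind})$ has a level-$d$ tree of size at most $2^w$, then $P(F)$ has a
  level-$d$ tree of width at most~$w$.
\end{cor}

The third ingredient deals with trees of small width. A \emph{$k$-consistent
family} for~$F$ consists of a non-empty set~$\HH_J$ of assignments to~$J$ for
every set~$J$ of at most $k$ blocks, such that
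\begin{itemize}
\item every $\sigma\in\HH_J$ satisfies all clauses $C\in F$ with
  $J(C)\subseteq J$, and
\item for $J'\subseteq J$, the restrictions of the members of~$\HH_J$ to~$J'$ are
  exactly the members of~$\HH_{J'}$.
\end{itemize}
We say that $\rho\in\HH_K$ \emph{locally implies} a constraint $g\geq0$ if there is
a set $J\supseteq K$ of at most $k$ blocks, containing all variables of~$g$, such
that $g(\sigma)\geq0$ for every $\sigma\in\HH_J$ that extends~$\rho$.

\begin{lemma}[Consistent Leaf Lemma]\label{lem:leaf}
  Let $F$ be a CNF whose clauses touch at most $w\geq1$ blocks each, let $\HH$ be
  a $2w$-consistent family for~$F$, and let $T$ be a tree of width at most~$w$.
  Then there are a leaf~$L$, a set~$K$ of at most $w$ blocks and $\rho\in\HH_K$
  such that $\rho$ locally implies every constraint of $T_L(P(F))$.
\end{lemma}

For both theorems it then remains to turn~$\rho$ into a pseudo-expectation for
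this leaf. For Theorem~\ref{thm:lower}, we condition the functional from
Theorem~\ref{thm:sos} on~$\rho$. For Theorem~\ref{thm:hard}, no such functional is
given to us. There we first apply another selector substitution, after which the
uniform distribution on the extensions of~$\rho$ works.

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:split}}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
  We first ignore $c$ and~$b$. Starting with $Y_v=\{0,1\}^m$ at the root, we define
  sets $Y_v\subseteq\{0,1\}^m$ with
  \begin{equation}\label{eq:density}
    \card{Y_v}\geq 2^m\cdot\frac{\card{T(v)}}{\card{T}} .
  \end{equation}
  At an inner node~$v$, let $\tau_v$ be the least integer such that
  $f_v\leq\tau_v$ holds on at least a $\card{T(v_\leq)}/\card{T(v)}$ fraction
  of~$Y_v$. Put
  \[
    Y_{v_\leq}\define\{y\in Y_v \mid f_v(y)\leq\tau_v\},\qquad
    Y_{v_\geq}\define\{y\in Y_v \mid f_v(y)\geq\tau_v\}.
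  \]
  By the minimality of~$\tau_v$, the second set contains more than a
  $\card{T(v_\geq)}/\card{T(v)}$ fraction of~$Y_v$. Thus \eqref{eq:density} passes
  to both children.

  Let $I_v$ be the set of coordinates that are constant on~$Y_v$. Then
  $\card{Y_v}\leq2^{m-\card{I_v}}$, so \eqref{eq:density} gives
  $\card{I_v}\leq\log\card{T}$. A coordinate that is constant on~$Y_v$ is also
  constant on its subsets. This proves~\ref{it:small}.

  Now fix $c$ and~$b$, and let $X\define\{y\in\{0,1\}^m\mid y_c=b\}$. We define
  non-empty sets $Z_v\subseteq X$ such that
  \begin{equation}\label{eq:follow}
    Z_v=Y_v\cap X\qquad\text{whenever }Y_v\cap X\neq\emptyset .
  \end{equation}
  At the root, take $Z_v=X$. At an inner node~$v$, let $\theta\define\theta_v(c,b)$
  be the point of the interval $[\min_{Z_v}f_v,\ \max_{Z_v}f_v]$ that is closest
  to~$\tau_v$. This is an integer. Put
  \[
    Z_{v_\leq}\define\{y\in Z_v \mid f_v(y)\leq\theta\},\qquad
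    Z_{v_\geq}\define\{y\in Z_v \mid f_v(y)\geq\theta\}.
  \]
  Both sets are non-empty, because $\theta$ lies in the interval.

  To verify~\eqref{eq:follow} for~$v_\leq$, suppose that
  $Y_{v_\leq}\cap X\neq\emptyset$. Then $Z_v=Y_v\cap X$ and
  $\min_{Z_v}f_v\leq\tau_v$. Hence $\theta=\min\{\tau_v,\max_{Z_v}f_v\}$, and the
  conditions $f_v\leq\theta$ and $f_v\leq\tau_v$ are equivalent on~$Z_v$. So
  $Z_{v_\leq}=Y_{v_\leq}\cap X$. The argument for~$v_\geq$ is symmetric.

  For a leaf~$L$, let $y^L(c,b)$ be any point of~$Z_L$. It belongs to~$Z_v$ for
  every node~$v$ on the path to~$L$, which proves~\ref{it:point}.

  Finally, let $c\notin I_{v_\leq}\cup I_{v_\geq}$. For either value of~$b$, the
  set~$X$ then meets both $Y_{v_\leq}$ and $Y_{v_\geq}$. By~\eqref{eq:follow}, the
  set~$Z_v$ contains a point with $f_v\leq\tau_v$ and a point with $f_v\geq\tau_v$.
  Therefore $\theta_v(c,0)=\tau_v=\theta_v(c,1)$, which proves~\ref{it:equal}.
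\end{proof}

\subsection{Proofs of Lemma~\ref{lem:conform} and Corollary~\ref{cor:conform}}

\begin{proof}[Proof of Lemma~\ref{lem:conform}]
  Let $F$ have $n$ variables and $p$ blocks, and recall that $m\geq6n$. Collect the
  selectors in one vector~$x$. Write the disjunction of~$T$ at an inner node~$v$ as
  $\ell_v\leq\delta_v\lor\ell_v\geq\delta_v+1$, where
  \[
    \ell_v(x,y)=\alpha_v^\top x+\sum_{i=1}^n\beta_{v,i}^\top y_i .
  \]
  For each $i\in[n]$, apply Lemma~\ref{lem:split} to~$T$ and the functions
  $y_i\mapsto\beta_{v,i}^\top y_i$. Denote the resulting objects by $I_{v,i}$,
  $\theta_{v,i}(c,b)$ and $y_i^L(c,b)$.

  We first choose values for the selectors. For $\pi=(\pi_1,\dots,\pi_p)\in[m]^p$,
  define
  \[
    K_v\define\{\,j(i)\mid i\in[n],\ \pi_{j(i)}\in I_{v,i}\,\}.
  \]
  Let $\pi$ be uniformly random, and fix a leaf~$L$. The sets $I_{L,i}$ do not
  depend on~$\pi$, so the $p$ events $j\in K_L$ are independent. Since
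  $\card{I_{L,i}}\leq\log\card{T}\leq w$, their probabilities sum to at most
  $nw/m\leq w/6$. A union bound over all sets of $w+1$ blocks gives
  \[
    \Pr\bigl[\card{K_L}>w\bigr]\leq\frac{(w/6)^{w+1}}{(w+1)!}
    \leq\Bigl(\frac e6\Bigr)^{w+1}<2^{-(w+1)} .
  \]
  There are at most $2^w$ leaves, so we can fix~$\pi$ such that $\card{K_L}\leq w$
  for all of them. By Lemma~\ref{lem:split}\ref{it:small}, we have
  $K_v\subseteq K_{v_\leq}\cap K_{v_\geq}$. Thus $\card{K_v}\leq w$ holds for every
  node. We abbreviate $c_i\define\pi_{j(i)}$, and we also regard~$\pi$ as a binary
  vector of values for~$x$.

  Let $T'$ be the tree conforming to~$T$ that branches at~$v$ on
  $\ell'_v\leq\delta_v\lor\ell'_v\geq\delta_v+1$, where
  \[
    \ell'_v(z)\define\alpha_v^\top\pi+\sum_{i=1}^n
    \bigl((1-z_i)\,\theta_{v,i}(c_i,0)+z_i\,\theta_{v,i}(c_i,1)\bigr).
  \]
  All coefficients and the constant term of~$\ell'_v$ are integers, so this is a
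  disjunction. If $j(i)\notin K_{v_\leq}\cup K_{v_\geq}$, then
  $c_i\notin I_{v_\leq,i}\cup I_{v_\geq,i}$, and the coefficient of~$z_i$ vanishes
  by Lemma~\ref{lem:split}\ref{it:equal}. Hence $T'$ has width at most~$w$.

  For a leaf~$L$, define the affine map $\varphi\colon z\mapsto(x,y)$ by
  \[
    x=\pi,\qquad y_i=(1-z_i)\,y_i^L(c_i,0)+z_i\,y_i^L(c_i,1)\quad\text{for }i\in[n].
  \]
  It maps binary points to binary points, and it satisfies $y_{i,c_i}=z_i$. We show
  that $\varphi$ embeds $T'_L(P(F))$ in $T_L(P(F^{\ind}))$. The bounds hold at
  every binary point, so for them we take $g'=0$.

  Consider a clause $C^s$ of $F^{\ind}$. If $s_j\neq\pi_j$ for some $j\in J(C)$,
  then one of its selector literals is true at~$\pi$. So $g_{C^s}\circ\varphi\geq0$
  on the cube. Otherwise all its selector literals are false, and
  $g_{C^s}\circ\varphi=g_C$.

  It remains to consider the branching constraint of an ancestor~$v$ of~$L$. If $L$
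  lies in $T(v_\leq)$, then Lemma~\ref{lem:split}\ref{it:point} yields, for every
  $z\in\{0,1\}^n$,
  \[
    \ell_v(\varphi(z))=\alpha_v^\top\pi+\sum_{i=1}^n\beta_{v,i}^\top y_i^L(c_i,z_i)
    \leq\alpha_v^\top\pi+\sum_{i=1}^n\theta_{v,i}(c_i,z_i)=\ell'_v(z).
  \]
  Thus $(\delta_v-\ell_v)\circ\varphi\geq\delta_v-\ell'_v$ on the cube. If $L$ lies
  in $T(v_\geq)$, then the displayed inequality is reversed, and we obtain
  $(\ell_v-\delta_v-1)\circ\varphi\geq\ell'_v-\delta_v-1$. In both cases, the
  right-hand side defines the corresponding branching constraint of~$T'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conform}]
  By Lemma~\ref{lem:conform}, it suffices to show the following: if $\varphi$
  embeds~$Q$ in~$P$ and $E$ is a pseudo-expectation of level~$d$ for~$Q$, then
  $f\mapsto E[f\circ\varphi]$ is one for~$P$.

  This functional is linear and maps $1$ to~$1$. Let $q$ have degree at most~$d$.
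  Since $\varphi$ is affine, so does $\tilde q\define q\circ\varphi$, and hence
  $E[\tilde q^2]\geq0$. Let $g\geq0$ be a constraint of~$P$, and let $g'$ be as in
  the definition of an embedding. The affine function $g\circ\varphi-g'$ is
  non-negative on the cube. Therefore
  \[
    g\circ\varphi=g'+\mu_0+\sum_{i=1}^n\mu_ih_i
    \qquad\text{with }\mu_0,\dots,\mu_n\geq0\text{ and }h_i\in\{z_i,1-z_i\},
  \]
  where $\mu_0$ is the minimum of $g\circ\varphi-g'$ on the cube. Each $h_i\geq0$ is
  a constraint of~$Q$. It follows that $E[\tilde q^2\cdot(g\circ\varphi)]\geq0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:leaf}}

\begin{proof}[Proof of Lemma~\ref{lem:leaf}]
  We walk from the root to a leaf and keep an assignment $\rho_v\in\HH_{K_v}$ at the
  current node~$v$. At the root, it is arbitrary.

  Suppose that we are at an inner node~$v$ with the disjunction
  $\ell\leq\delta\lor\ell\geq\delta+1$. Let $K_0\define K_{v_\leq}\cap K_{v_\geq}$,
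  and extend~$\rho_v$ to some $\rho_0\in\HH_{K_0}$. Split the linear form as
  $\ell=\ell_0+\ell_\leq+\ell_\geq$, where the three parts involve only variables
  from $K_0$, from $K_{v_\leq}\setminus K_0$ and from $K_{v_\geq}\setminus K_0$,
  respectively. Among the extensions of~$\rho_0$, choose
  $\rho_\leq\in\HH_{K_{v_\leq}}$ minimizing~$\ell_\leq$, and
  $\rho_\geq\in\HH_{K_{v_\geq}}$ maximizing~$\ell_\geq$. Consider the integer
  \[
    \gamma\define\ell_0(\rho_0)+\ell_\leq(\rho_\leq)+\ell_\geq(\rho_\geq).
  \]
  If $\gamma\leq\delta$, we move to~$v_\leq$ with the assignment~$\rho_\leq$.
  Otherwise $\gamma\geq\delta+1$, and we move to~$v_\geq$ with~$\rho_\geq$.

  Let $L$ be the leaf that we reach, $K\define K_L$ and $\rho\define\rho_L$. Then
  $\rho$ extends $\rho_v$ for all nodes~$v$ on the path. A bound on~$z_i$ is locally
  implied with $J=K\cup\{j(i)\}$, and the constraint of a clause~$C$ is locally
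  implied with $J=K\cup J(C)$.

  Now consider a step from~$v$ to~$v_\leq$, in the notation above. Let
  $J\define K\cup K_{v_\geq}$. This set has at most $2w$ blocks and contains
  $K_{v_\leq}\cup K_{v_\geq}$. Let $\sigma\in\HH_J$ extend~$\rho$. Then $\sigma$
  extends~$\rho_\leq$. Its restriction to $K_{v_\geq}$ lies in $\HH_{K_{v_\geq}}$ and
  extends~$\rho_0$, so $\ell_\geq(\sigma)\leq\ell_\geq(\rho_\geq)$. Hence
  $\ell(\sigma)\leq\gamma\leq\delta$. For a step to~$v_\geq$, we take
  $J\define K\cup K_{v_\leq}$ and obtain $\ell(\sigma)\geq\gamma\geq\delta+1$ in the
  same way.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

We show more generally that the index substitution converts lower bounds on the
level into lower bounds on the size.

\begin{lemma}\label{lem:lift}
  Let $F$ be a CNF in which every variable forms its own block and every clause has
  at most $w\geq1$ literals. If $P(F)$ has a pseudo-expectation of level $2w+2d$,
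  then every level-$d$ tree for $P(F^{\ind})$ has size greater than~$2^w$.
\end{lemma}

\begin{proof}
  Let $E$ be the given pseudo-expectation. For an assignment~$\sigma$ to a set~$J$ of
  at most $2w$ variables, let $\one_\sigma$ be the indicator function of its
  extensions. It has degree~$\card{J}$ and equals its own square, so
  $E[\one_\sigma]\geq0$. Put
  \[
    \HH_J\define\{\sigma\in\{0,1\}^J\mid E[\one_\sigma]>0\}.
  \]
  The numbers $E[\one_\sigma]$ form a probability distribution on $\{0,1\}^J$, and
  for $J'\subseteq J$ the distribution for~$J'$ is a marginal of the one for~$J$. If
  $\sigma$ falsifies a clause~$C\in F$, then $\one_\sigma^2g_C=-\one_\sigma$, which
  forces $E[\one_\sigma]=0$. Thus $\HH$ is a $2w$-consistent family.

  Suppose that $P(F^{\ind})$ has a level-$d$ tree of size at most~$2^w$. By
  Corollary~\ref{cor:conform}, the program $P(F)$ has a level-$d$ tree~$T$ of width
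  at most~$w$. Take $L$, $K$ and~$\rho$ from Lemma~\ref{lem:leaf}, and define
  \[
    E_\rho[f]\define E[\one_\rho f]\,/\,E[\one_\rho].
  \]
  Let $q$ have degree at most~$d$. Then $E_\rho[q^2]\geq0$, because
  $\one_\rho q^2=(\one_\rho q)^2$. Let $g\geq0$ be a constraint of $T_L(P(F))$, and
  let $J\supseteq K$ witness that $\rho$ locally implies it. Summing over all
  $\sigma\in\{0,1\}^J$ that extend~$\rho$, we have
  \[
    E[\one_\rho q^2g]=\sum_\sigma g(\sigma)\,E[\one_\sigma q^2].
  \]
  If $\sigma\in\HH_J$, then $g(\sigma)\geq0$ and
  $E[\one_\sigma q^2]=E[(\one_\sigma q)^2]\geq0$. If $\sigma\notin\HH_J$, we use that
  the bilinear form $(f,h)\mapsto E[fh]$ is positive semidefinite on polynomials of
  degree at most $2w+2d$. The Cauchy-Schwarz inequality gives
  $E[\one_\sigma q^2]^2\leq E[\one_\sigma]\,E[q^4]=0$. So all summands are
  non-negative. Hence $E_\rho$ is a pseudo-expectation of level~$d$ for $T_L(P(F))$,
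  which contradicts the choice of~$T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
  Take $F$ from Theorem~\ref{thm:sos}, with singleton blocks and with $n$ so large
  that $w\define\lfloor\varepsilon_0n/4\rfloor\geq3$. For $d\leq w$ we have
  $2w+2d\leq\lfloor\varepsilon_0n\rfloor$. By Lemma~\ref{lem:lift}, every level-$d$
  tree for the infeasible program $P(F^{\ind})$ has size greater than~$2^w$. Since
  $6n\leq m<12n$, this program has $N=n(m+\log m)=\Theta(n^2)$ variables and
  $O(nm^3)=O(N^2)$ constraints. Finally, $w=\Omega(\sqrt N)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:hard} and Corollary~\ref{cor:auto}}

Fix~$d$, and let $F$ be a CNF with $n$ variables. We define a second selector
substitution~$F^{\mask}$.

Let $r$ be the least positive integer with $2^r>(n+r)^{2d}$. As $d$ is fixed, we have
$2^r=n^{O(1)}$. Start with the list of unit vectors $e_1,\dots,e_r\in\F_2^r$, and append
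vectors $a_1,\dots,a_n$ one at a time. Each is chosen so that it is not a sum of at most
$2d$ vectors of the current list, the empty sum included. This is possible, and takes
polynomial time, because there are at most $(n+r)^{2d}$ such sums. Any $2d+1$ or fewer
vectors of the final list are linearly independent over~$\F_2$.

Now introduce one variable~$u_i$ for each~$z_i$. Let $\lambda_i(s)$ be~$u_i$ if
$a_i^\top s=0$ in~$\F_2$, and $\lnot u_i$ otherwise. We put
$F^{\mask}\define F[\lambda]$. Its decoding map is $z_i=u_i\oplus a_i^\top x_{j(i)}$.

\begin{obs}\label{obs:mask}
  Let $\sigma$ be an assignment to a set~$J$ of blocks of~$F$. Choose uniformly at
  random an assignment to the blocks~$J$ of $F^{\mask}$ that decodes to~$\sigma$. Then
  any $2d+1$ or fewer of its bits are independent and uniform.
\end{obs}

\begin{proof}
  Different blocks are independent. In block~$j$, the selector~$x_j$ is uniform, and the
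  bits are $e_k^\top x_j$ for $k\in[r]$ and $\sigma_i\oplus a_i^\top x_j$ for $j(i)=j$.
  Linearly independent forms in a uniform vector over~$\F_2$ are independent and
  uniform.
\end{proof}

\begin{lemma}\label{lem:width}
  Let $F$ be a CNF whose clauses touch at most $w\geq1$ blocks each, and suppose that $F$
  has no resolution refutation of block-width at most~$2w$. Then every level-$d$ tree for
  $P((F^{\mask})^{\ind})$ has size greater than~$2^w$.
\end{lemma}

\begin{proof}
  We first construct a $2w$-consistent family for~$F$, as in~\cite{AD08}. Let $\DD$ be
  the set of clauses that can be derived from~$F$ by resolution using only clauses that
  touch at most $2w$ blocks. It contains~$F$, but not the empty clause. For
  $\card{J}\leq2w$, let $\HH_J$ consist of the assignments to~$J$ that falsify no clause
  of~$\DD$. Here a partial assignment falsifies a clause if it makes all its literals
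  false. The empty assignment lies in~$\HH_\emptyset$, and the family is closed under
  restriction.

  To obtain extensions, consider an assignment to some of the variables in the blocks~$J$
  that falsifies no clause of~$\DD$, and a further variable~$z_i$ in these blocks.
  Suppose that each value of~$z_i$ leads to a falsified clause of~$\DD$. Then one of these
  two clauses contains~$z_i$ and the other contains~$\lnot z_i$. Their resolvent touches
  only blocks in~$J$, so it lies in~$\DD$. But it is falsified already, a contradiction.
  We can therefore extend one variable at a time, and $\HH$ is $2w$-consistent.

  Let $\HH'_J$ be the set of assignments to the blocks~$J$ of $F^{\mask}$ whose decoding
  lies in~$\HH_J$. Decoding acts blockwise and is surjective, so $\HH'$ is a
  $2w$-consistent family for $F^{\mask}$.

  Suppose that the lemma fails. By Corollary~\ref{cor:conform}, the program
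  $P(F^{\mask})$ has a level-$d$ tree~$T$ of width at most~$w$. Take $L$, $K$ and
  $\rho\in\HH'_K$ from Lemma~\ref{lem:leaf}. Let $\E$ denote the expectation with respect
  to the uniform distribution on all total assignments that extend~$\rho$. We claim that
  $\E$ is a pseudo-expectation of level~$d$ for $T_L(P(F^{\mask}))$, which is the desired
  contradiction.

  Clearly $\E[1]=1$ and $\E[q^2]\geq0$. Let $q$ have degree at most~$d$, let $g\geq0$ be a
  constraint at~$L$, and let $J\supseteq K$ witness that $\rho$ locally implies it. Extend
  the decoding of~$\rho$ to some $\sigma\in\HH_J$. Let $\E_\sigma$ denote the expectation
  conditioned on the event that the blocks in~$J$ decode to~$\sigma$. On this event, the
  restriction to~$J$ lies in~$\HH'_J$ and extends~$\rho$. So $g\geq0$ holds there, and
  $\E_\sigma[q^2g]\geq0$.

  Under the conditional distribution, the blocks outside~$J$ remain uniform and independent
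  of the others. By Observation~\ref{obs:mask}, applied to $J\setminus K$, any $2d+1$ or
  fewer variables outside the blocks~$K$ are therefore still independent and uniform. Thus
  $\E$ and $\E_\sigma$ agree on polynomials of degree at most $2d+1$. We conclude that
  $\E[q^2g]=\E_\sigma[q^2g]\geq0$.
\end{proof}

For the other direction, we need that selector substitutions preserve short refutations of
small block-width. For pointers, this was observed in~\cite{GKMP20}.

\begin{obs}\label{obs:upper}
  If $F$ has a resolution refutation of length~$t$ and block-width at most~$k$, and
  $F[\lambda]$ is a selector substitution with selectors of $r$ bits, then $F[\lambda]$ has
  a resolution refutation of length at most $2^{r(k+1)+1}\,t$ and block-width at most $k+1$.
\end{obs}

\begin{proof}
  For each clause~$C$ of the given refutation, we derive all clauses~$C^s$. If $C\in F$,
  they belong to $F[\lambda]$. Otherwise, let $C$ be the resolvent of $C_0$ and~$C_1$
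  on~$z_i$, and let $j\define j(i)$. Then $J\define J(C_0)\cup J(C_1)=J(C)\cup\{j\}$ has at
  most $k+1$ elements. For each choice~$s$ of selector values for the blocks in~$J$, resolve
  $C_0^s$ and $C_1^s$ on the variable of $\lambda_i(s_j)$, where each clause uses the part
  of~$s$ that belongs to its blocks. The result consists of~$C^s$ and the literals stating
  $x_j\neq s_j$. If $j\in J(C)$, this is~$C^s$. Otherwise, we obtain~$C^s$ from the $2^r$
  results that differ only in~$s_j$ by $2^r-1$ resolution steps on the bits of~$x_j$. In
  total, at most $2\cdot2^{r(k+1)}$ clauses are used for~$C$, and they touch only blocks
  in~$J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
  Given~$G$, compute the CNF~$F$ from Theorem~\ref{thm:ref} and output
  $H\define(F^{\mask})^{\ind}$. In both substitutions, the selectors have $\nu^{O(1)}$
  possible values, and every clause touches at most $\kappa$ blocks. Hence $H$ can be
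  computed in polynomial time. It is unsatisfiable because $F$ is.

  If $G$ is satisfiable, then two applications of Observation~\ref{obs:upper} give a
  resolution refutation of~$H$ of length $\nu^{O(1)}$. Resolvents are level-$0$ cuts, so
  Observation~\ref{obs:cuts} gives a level-$0$ tree of size $\nu^{O(1)}$.

  If $G$ is unsatisfiable, let $w\define\lfloor\nu^\eta/2\rfloor$. For large~$\nu$ we have
  $w\geq\kappa$, and $F$ has no resolution refutation of block-width at most~$2w$. By
  Lemma~\ref{lem:width}, every level-$d$ tree for $P(H)$ has size greater than~$2^w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:auto}]
  Each of the listed systems polynomially simulates resolution. By
  Observation~\ref{obs:cuts}, a proof of size~$s$ in any of them yields a level-$d'$ tree of
  size $O(s)$, where $d'\define\max\{d,1\}$. Given a $3$-CNF~$G$, compute~$H$ by
  Theorem~\ref{thm:hard} for the level~$d'$, and run a supposed automating algorithm on~$H$.
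  If $G$ is satisfiable, it halts within a fixed polynomial number of steps. If $G$ is
  unsatisfiable and $\nu$ is large, this time does not suffice to write down any proof. So we
  could decide the satisfiability of~$G$ in polynomial time.

  For the last statement, the smallest sizes in the two cases of Theorem~\ref{thm:hard}
  differ by a factor of $2^{\nu^{\Omega(1)}}$, while $H$ has $N\leq\nu^{O(1)}$ variables. For
  sufficiently small~$\varepsilon$, an approximation within a factor of $2^{N^\varepsilon}$
  therefore distinguishes the two cases.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABI86} Alon, N., Babai, L., Itai, A.: A fast and simple randomized parallel
algorithm for the maximal independent set problem. J. Algorithms \textbf{7} (1986)

\bibitem{AD08} Atserias, A., Dalmau, V.: A combinatorial characterization of resolution
width. J. Comput. Syst. Sci. \textbf{74} (2008)

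\bibitem{AM20} Atserias, A., M\"uller, M.: Automating resolution is NP-hard. J. ACM
\textbf{67} (2020)

\bibitem{BCDJ22} Basu, A., Conforti, M., Di Summa, M., Jiang, H.: Complexity of
branch-and-bound and cutting planes in mixed-integer optimization -- II. Combinatorica
\textbf{42} (2022)

\bibitem{BFI18} Beame, P., Fleming, N., Impagliazzo, R., Kolokolova, A., Pankratov, D.,
Pitassi, T., Robere, R.: Stabbing planes. In: ITCS (2018). arXiv:1710.03219

\bibitem{BHP10} Beame, P., Huynh, T., Pitassi, T.: Hardness amplification in proof
complexity. In: STOC (2010)

\bibitem{BPS07} Beame, P., Pitassi, T., Segerlind, N.: Lower bounds for Lov\'asz-Schrijver
systems and beyond follow from multiparty communication complexity. SIAM J. Comput.
\textbf{37} (2007)

\bibitem{DT20} Dadush, D., Tiwari, S.: On the complexity of branching proofs. In: CCC (2020).
arXiv:2006.04124

\bibitem{Das05} Dash, S.: Exponential lower bounds on the lengths of some classes of
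branch-and-cut proofs. Math. Oper. Res. \textbf{30} (2005)

\bibitem{Das10} Dash, S.: On the complexity of cutting-plane proofs using split cuts. Oper.
Res. Lett. \textbf{38} (2010)

\bibitem{FGI21} Fleming, N., G\"o\"os, M., Impagliazzo, R., Pitassi, T., Robere, R., Tan,
L.Y., Wigderson, A.: On the power and limitations of branch and cut. In: CCC (2021).
arXiv:2102.05019

\bibitem{GGKS20} Garg, A., G\"o\"os, M., Kamath, P., Sokolov, D.: Monotone circuit lower
bounds from resolution. Theory Comput. \textbf{16} (2020)

\bibitem{GP23} Gl\"aser, M., Pfetsch, M.E.: Sub-exponential lower bounds for branch-and-bound
with general disjunctions via interpolation. arXiv preprint (August 2023)

\bibitem{GKMP20} G\"o\"os, M., Koroth, S., Mertz, I., Pitassi, T.: Automating cutting planes
is NP-hard. In: STOC (2020)

\bibitem{GoP18} G\"o\"os, M., Pitassi, T.: Communication lower bounds via critical block
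sensitivity. SIAM J. Comput. \textbf{47} (2018)

\bibitem{Gri01} Grigoriev, D.: Linear lower bound on degrees of Positivstellensatz calculus
proofs for the parity. Theor. Comput. Sci. \textbf{259} (2001)

\bibitem{GHP02} Grigoriev, D., Hirsch, E.A., Pasechnik, D.V.: Complexity of semialgebraic
proofs. Mosc. Math. J. \textbf{2} (2002)

\bibitem{GT91} Gr\"oger, H.D., Tur\'an, G.: On linear decision trees computing Boolean
functions. In: ICALP (1991)

\bibitem{KI06} Kojevnikov, A., Itsykson, D.: Lower bounds of static Lov\'asz-Schrijver
calculus proofs for Tseitin tautologies. In: ICALP (2006)

\bibitem{Las01} Lasserre, J.B.: An explicit exact SDP relaxation for nonlinear 0-1 programs.
In: IPCO (2001)

\bibitem{Lau03} Laurent, M.: A comparison of the Sherali-Adams, Lov\'asz-Schrijver, and
Lasserre relaxations for 0-1 programming. Math. Oper. Res. \textbf{28} (2003)

\bibitem{LS91} Lov\'asz, L., Schrijver, A.: Cones of matrices and set-functions and 0-1
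optimization. SIAM J. Optim. \textbf{1} (1991)

\bibitem{OP19} de Oliveira Oliveira, M., Pudl\'ak, P.: Representations of monotone Boolean
functions by linear programs. ACM Trans. Comput. Theory \textbf{11} (2019)

\bibitem{PS12} Pitassi, T., Segerlind, N.: Exponential lower bounds and integrality gaps for
tree-like Lov\'asz-Schrijver procedures. SIAM J. Comput. \textbf{41} (2012)

\bibitem{Pud97} Pudl\'ak, P.: Lower bounds for resolution and cutting plane proofs and
monotone computations. J. Symb. Log. \textbf{62} (1997)

\bibitem{Pud99} Pudl\'ak, P.: On the complexity of the propositional calculus. In: Sets and
Proofs. Cambridge University Press (1999)

\bibitem{RM99} Raz, R., McKenzie, P.: Separation of the monotone NC hierarchy. Combinatorica
\textbf{19} (1999)

\bibitem{RRW10} Rendl, F., Rinaldi, G., Wiegele, A.: Solving Max-Cut to optimality by
intersecting semidefinite and polyhedral relaxations. Math. Program. \textbf{121} (2010)

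\bibitem{REGR26} de Rezende, S.F., Engstr\"om, D., Ghannane, Y., Risse, K.: Superpolynomial
length lower bounds for tree-like semantic proof systems with bounded line size.
arXiv:2604.28172 (2026)

\bibitem{RGN21} de Rezende, S.F., G\"o\"os, M., Nordstr\"om, J., Pitassi, T., Robere, R.,
Sokolov, D.: Automating algebraic proof systems is NP-hard. In: STOC (2021)

\bibitem{Sch08} Schoenebeck, G.: Linear level Lasserre lower bounds for certain $k$-CSPs. In:
FOCS (2008)

\end{thebibliography}

\end{document}
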